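\documentclass[12pt]{amsart}
\usepackage{amssymb}
\newtheorem*{main}{Main Theorem}
\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{cor}{Corollary}
\theoremstyle{definition}
\newtheorem{dfn}{Definition}
\newtheorem{rem}{Remark}
\newcommand{\Kb}{\overline{K}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fl}{\mathfrak{l}}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Aut}{Aut}

\begin{document}
\title[Degrees of $n$ equations in $n$-space]{The Degrees of the $n$ Equations of an Algebraic Set in Affine $n$-Space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Storch and Eisenbud--Evans proved that every algebraic set in affine $n$-space is the zero set of $n$ polynomials. We determine how large the degrees of these polynomials must be. Over any infinite field, a set defined by equations of degree at most $d$ can be defined by $n$ equations of degree at most $25n^3d^{n/(n-1)}$. In characteristic zero, degree $d^{n/(n-1)}/(5n)$ is sometimes necessary, so the exponent is optimal for every $n\geq 2$. For $n\geq 3$ the same upper bound holds in two ideal-theoretic refinements: the theorem of Sathaye and Mohan Kumar on locally complete intersections, and Lyubeznik's theorem on reductions.
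\end{abstract}

\maketitle

\section{Introduction}
\label{sec:intro}
An algebraic set in affine $n$-space never needs many equations. Kronecker \cite{Kr} observed that $n+1$ suffice. Ninety years later Storch \cite{St} and Eisenbud and Evans \cite{EE} lowered this to $n$, which a single point shows to be best possible. Kronecker's reduction costs nothing in degree: over an infinite field, $n+1$ general linear combinations of the given equations will do. It is therefore a standard tool in effective algebraic geometry \cite{He,CRW}. In this paper we find the cost of dropping the last equation. Up to factors polynomial in $n$, the degree grows from $d$ to $d^{n/(n-1)}$.

The proofs in \cite{St,EE} come without degree bounds. They proceed by induction on dimension, and each new polynomial has to treat separately the components left over by the earlier ones. Bounding its degree by the degree of those components leads to an estimate doubly exponential in $n$. Two later refinements are also purely qualitative. Sathaye \cite{Sa} and Mohan Kumar \cite{MK}, settling a conjecture of Forster, showed that a locally complete intersection ideal has $n$ generators. Lyubeznik \cite{Ly} showed that over an infinite field every ideal has a reduction with $n$ generators. The closest quantitative results we know of allow more equations. Besides the effective forms of Kronecker's theorem just cited, Blanco, Jeronimo and Solern\'o \cite{BJS} generate the ideal of a smooth variety $X$ by $(n-\dim X)(1+\dim X)$ polynomials of degree at most $\deg X$. For exactly $n$ equations we know of no earlier polynomial upper bound, and of no earlier superlinear lower bound.

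\begin{rem}
Our zero sets are always taken over an algebraic closure. If one only asks for the same rational points over a finite field, then $n$ equations of the original degree suffice \cite{Ba}.
\end{rem}

Throughout, $K$ is an infinite field, $S:=K[x_1,\ldots,x_n]$, and $V(\cdot)$ denotes a zero set in $\Kb^n$. For an ideal $I\subseteq S$ and a point $P\in\Kb^n$, we write $\fm_P$ for the maximal ideal of $P$ in $\Kb[x_1,\ldots,x_n]$ and $I_P$ for the ideal generated by $I$ in the local ring at $P$. A root of $n$ polynomials is {\bf simple} if their Jacobian determinant is nonzero there.

\begin{dfn}
An ideal $J\subseteq I$ is a {\bf reduction} of $I$ if $I^{k+1}=JI^k$ for some $k$. We say that $I$ satisfies {\bf Forster's condition} if, for every $m\geq 1$, the set of $P\in V(I)$ at which $I_P$ needs exactly $m$ generators has dimension at most $n-m$ (and so is empty when $m>n$).
\end{dfn}

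\noindent
Every locally complete intersection ideal satisfies Forster's condition.

\begin{main}
Let $n\geq 2$ and $d\geq 1$, and let $I\subseteq S$ be a nonzero ideal generated by polynomials of degree at most $d$. Then there are $G_1,\ldots,G_n\in I$ with
\[ \deg G_i\leq 25\,n^3\,d^{\,n/(n-1)} \]
and with the following properties:
\begin{enumerate}
\item $V(G_1,\ldots,G_n)=V(I)$.
\item If $n\geq 3$, then $(G_1,\ldots,G_n)$ is a reduction of $I$.
\item If $n\geq 3$ and $I$ satisfies Forster's condition, then $(G_1,\ldots,G_n)=I$.
\end{enumerate}
In the other direction:
\begin{enumerate}
\setcounter{enumi}{3}
\item If $K$ has characteristic zero, there is a finite set $X\subset\Z^n$, with ideal generated in degree at most $d$, such that any $n$ polynomials over $\Kb$ with zero set $X$ include one of degree at least $d^{\,n/(n-1)}/(5n)$.
\end{enumerate}
\end{main}

The upper bound does not depend on the number of generators of $I$, and $V(I)$ may be singular or have components of different dimensions. The bound is polynomial in $n$ and $d$ together, although the degree of $V(I)$ can be as large as $d^n$. Combining (3) with the theorem of \cite{BJS} quoted above gives an effective form of Forster's conjecture.

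\begin{cor}
Let $K$ be algebraically closed, let $n\geq 3$, and let $X\subsetneq K^n$ be a smooth equidimensional variety of degree $\delta\geq1$. Then the ideal of $X$ is generated by $n$ polynomials of degree at most $25n^3\delta^{\,n/(n-1)}$. \qed
\end{cor}

Here is the idea of the upper bound. A general choice of $n$ elements of $I$ defines $V(I)$ together with finitely many {\bf stray roots}. The plan of then subtracting these roots goes back to \cite{Sa,MK,Ly}, and our task is to carry it out in low degree. We pass a vertical line through each stray root and use a few row operations to make each line a connected component of the curve cut out by the last $n-1$ equations. The first equation can then be made equal to $1$ on the lines without disturbing anything else. The main cost is interpolation at about $d^n$ points of $\Kb^{n-1}$, and this is where the exponent $n/(n-1)$ arises.

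To show that the interpolation is as cheap as a dimension count allows, we specialize to an explicit system whose roots lie over a grid. Deforming to a system with known roots is a familiar device in elimination theory; see the generalized characteristic polynomials of Canny \cite{Ca} and Rojas \cite{Ro}. We combine it with a monodromy argument in the style of the uniform position principle \cite{Ha}. The lower bound adapts to affine space Mumford's use of $2$-forms in the study of zero-cycles \cite{Mu}.

\begin{rem}
Our upper and lower bounds differ by the factor $125n^4$, which we have not tried to optimize. We do not treat finite ground fields, projective space, the lower bound in positive characteristic, or statements (2) and (3) for $n=2$.
\end{rem}

Section \ref{sec:ex} shows the constructions in small cases and disposes of the upper bound for $n=2$. Section \ref{sec:interp} controls the position of the stray roots. Section \ref{sec:proof} erases them, proves the lower bound, and assembles the Main Theorem.

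\section{Examples}
\label{sec:ex}
From now on we write $y:=x_n$ and $x:=(x_1,\ldots,x_{n-1})$, and we let $\pi(x,y):=x$. For a point $z=(x_z,y_z)$, the {\bf vertical line} through $z$ is $L_z:=\pi^{-1}(x_z)$.

\subsection{Sixty-Four Roots over a Grid}
Consider the following system of three quartics over $\C$:
\[ x_1^4-y^2,\qquad x_2^4-\tfrac12\bigl((1-i)y+(1+i)y^3\bigr),\qquad y^4-1. \]
As $y$ runs through $1,i,-1,-i$, the pair $(x_1^4,x_2^4)$ runs through $(1,1)$, $(-1,1)$, $(1,-1)$, $(-1,-1)$. So there are $64$ simple roots, and $\pi$ maps them bijectively onto the $8\times 8$ grid $x_1^8=x_2^8=1$. Any function on the roots is therefore given by a polynomial of degree at most $14$ in $x_1,x_2$ alone. Lemma \ref{lem:start} generalizes this system.

\subsection{Erasing One Root}
Let $n=3$ and $I=(x_1-1,y)$, and suppose we start from the poor choice
\[ g_1=y,\qquad g_2=x_1(x_1-1+y),\qquad g_3=x_2(x_1-1). \]
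These polynomials define the line $V(I)$ and one stray root, the origin. The curve $g_2=g_3=0$ contains the vertical line $L$ through the origin, but another of its components meets $L$ at $(0,0,1)$. Replacing $g_2$ by $G_2:=g_2-x_1g_1=x_1(x_1-1)$ detaches $L$. With $G_3:=g_3$ we have $(G_2,G_3)^T=M\,(x_1,x_2)^T$, where $M$ is $x_1-1$ times the identity matrix. The determinant $(x_1-1)^2$ equals $1$ on $L$ and vanishes on the rest of $V(G_2,G_3)$. So
\[ G_1:=y+(1-y)(x_1-1)^2 \]
equals $1$ on $L$, and $(G_1,G_2,G_3)=I$. Proposition \ref{prop:erase} does this for many roots at once.

\subsection{The Plane}
\label{sub:plane}
For $n=2$ it is enough to count degrees in the argument of \cite{St,EE}. Suppose $I=(f_1,\ldots,f_s)\subseteq K[x,y]$, where the $f_j$ have degree at most $d$ and no common factor. Two general linear combinations of the $f_j$ are coprime, so $\dim_K S/I\leq d^2$ by B\'ezout's theorem. Hence $I$ contains a nonzero $G_1\in K[x]$ of degree at most $d^2$.

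For each irreducible factor $\rho$ of $G_1$, the image of $I$ in $(K[x]/\rho)[y]$ is principal. It has a generator $\sum c_jf_j$ in which each $c_j$ has degree at most $d$ in $y$. By the Chinese remainder theorem, we can find $c_j\in S$, of degree less than $d^2$ in $x$ and at most $d$ in $y$, such that $G_2:=\sum c_jf_j$ is a generator for every $\rho$. Then
\[ V(G_1,G_2)=\bigcup_\rho V(\rho,G_2)=\bigcup_\rho \bigl(V(\rho)\cap V(I)\bigr)=V(I), \]
and both degrees are at most $3d^2$.

The quadratic growth is real. Take $5050$ points of $\C^2$ with algebraically independent coordinates. They are the intersection of three curves of degree $100$. By Theorem \ref{thm:lower} below, two curves which meet in $\C^2$ in exactly these points must both have degree at least $1123$, whatever tangencies they have and however they meet at infinity.

\section{Interpolation at the Stray Roots}
\label{sec:interp}
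In this section $n\geq 3$.

\begin{dfn}
Let $Z\subset\Kb^n$ be finite and $z\in Z$. A {\bf separator} for $z$ in $Z$ is a polynomial $\sigma\in\Kb[x]$, not involving $y$, with $\sigma(x_z)=1$ and $\sigma(x_w)=0$ for all $w\in Z\setminus\{z\}$. We call $Z$ {\bf $e$-independent} if each of its points has a separator of degree at most $e$. We use the same terms over extensions of $\Kb$.
\end{dfn}

Thus $Z$ is $e$-independent exactly when the evaluations at the $x_z$, for $z\in Z$, form a linearly independent family of functionals on the polynomials in $x$ of degree at most $e$. This is an open condition on tuples of points.

\begin{lemma}
\label{lem:start}
Let $t\geq 1$, $q:=\lceil t^{1/(n-1)}\rceil$ and $e_0:=(n-1)(tq-1)$. There are polynomials $u_1,\ldots,u_n$ over $\Kb$, of degree at most $t$, with exactly $t^n$ common roots. These roots are simple and form an $e_0$-independent set.
\end{lemma}

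\begin{proof}
Let $\psi$ be a univariate polynomial of degree $t$ with distinct roots. Since $\psi'\neq0$, the polynomial $\psi-c$ has distinct roots for all but finitely many $c\in\Kb$. Choose a set $\Lambda$ of $q$ such values of $c$. As $q^{n-1}\geq t$, we can choose distinct vectors $c^{(1)},\ldots,c^{(t)}\in\Lambda^{n-1}$. Choose also distinct $y_1,\ldots,y_t\in\Kb$, and polynomials $\phi_i(y)$ of degree less than $t$ with $\phi_i(y_k)=c^{(k)}_i$. Put
\[ u_i:=\psi(x_i)-\phi_i(y)\quad(1\leq i\leq n-1),\qquad u_n:=\prod_{k=1}^t(y-y_k). \]
This system has $t^n$ roots, and its Jacobian matrix is triangular and invertible at each of them. The $x$-coordinates of a root determine $c^{(k)}$, hence $k$, hence $y$. So $\pi$ maps the roots injectively into the grid $(\psi^{-1}\Lambda)^{n-1}$, whose side has $tq$ elements. Products of univariate Lagrange polynomials give separators of degree $(n-1)(tq-1)$.
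\end{proof}

This system will account for only a constant fraction of the stray roots. The others are reached by symmetry, through the following theorem.

\begin{thm}[Horn \cite{Ho}, Rado \cite{Ra}]
\label{thm:rh}
A finite family $(\ell_w)_{w\in W}$ of vectors can be partitioned into $r$ linearly independent subfamilies if and only if $|A|\leq r\dim\operatorname{span}(\ell_w\mid w\in A)$ for every $A\subseteq W$. \qed
\end{thm}

\begin{lemma}
\label{lem:three}
Suppose that a group of permutations of $W$ is transitive and carries independent subfamilies of $(\ell_w)_{w\in W}$ to independent subfamilies. If some independent subfamily has at least $|W|/3$ members, then the family can be partitioned into three independent subfamilies.
\end{lemma}

\begin{proof}
Let $B\subseteq W$ index that subfamily and let $A\subseteq W$. The average of $|A\cap\gamma B|$ over all $\gamma$ in the group is $|A||B|/|W|\geq|A|/3$. So $A$ contains an independent subset with at least $|A|/3$ elements, and Theorem \ref{thm:rh} applies.
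\end{proof}

We can now describe a general $n$-tuple of elements of $I$.

\begin{prop}
\label{prop:general}
Let $I=(f_1,\ldots,f_s)$, where the $f_j\in S$ have degree at most $d$ and no common factor. Put $X:=V(I)$ and $t:=nd$, and let $e_0$ be as in Lemma \ref{lem:start}. Then there is $g=(g_1,\ldots,g_n)\in I^{\times n}$, of degree at most $(n+1)d$, such that:
\begin{enumerate}
\item[(a)] $Z:=V(g)\setminus X$ is finite and consists of simple roots.
\item[(b)] No line $L_z$ with $z\in Z$ meets $X$.
\item[(c)] $Z$ is $3e_0$-independent.
\item[(d)] For every $P\in X$, the ideal $(g)_P$ is a reduction of $I_P$. If $I$ satisfies Forster's condition, then $(g)_P=I_P$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $\cA$ be the affine space of $n\times s$ matrices $a=(a_{ij})$ whose entries are polynomials over $\Kb$ of degree at most $t$, and put $g_i:=\sum_j a_{ij}f_j$. We show that each property holds on a dense open subset of $\cA$. This suffices, because the $K$-points of $\cA$ are dense.

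Let $U:=\Kb^n\setminus X$. For distinct $z,w\in U$, the linear map $a\mapsto(g(z),g(w))\in\Kb^{2n}$ is onto. Indeed, some $f_j$ is nonzero at $z$, we may multiply it by a linear polynomial vanishing at $w$ but not at $z$, and the same holds with $z$ and $w$ exchanged. Hence
\begin{align*}
\Gamma_1&:=\{(a,z)\in\cA\times U\mid g(z)=0\},\\
\Gamma_2&:=\{(a,z,w)\in\cA\times U^2\mid z\neq w,\ g(z)=g(w)=0\}
\end{align*}
are vector bundles over irreducible varieties. Both are irreducible, of dimension $\dim\cA$.

We single out one point $a^0\in\cA$. We may assume $f_1\neq0$. Take the system $u$ of Lemma \ref{lem:start} and translate it so that $f_1$ is nonzero at all its roots. Let $a^0$ have first column $u$ and all other columns zero. The corresponding system $f_1u$ has $t^n$ simple roots in $U$ which form an $e_0$-independent set.

\smallskip\noindent
{\it Proof of (a) and (b).} The pairs $(a,z)$ for which $z$ is not simple form a closed subset of $\Gamma_1$, and $a^0$ shows that it is proper. Since the $f_j$ have no common factor, $\dim X\leq n-2$. So the pairs with $x_z\in\overline{\pi(X)}$ also form a proper closed subset. Neither subset can dominate $\cA$. By B\'ezout's inequality, a system $g$ has at most $(t+d)^n$ simple roots, so $Z$ is finite for general $a$.

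\smallskip\noindent
{\it Proof of (c).} Given the bound on $|Z|$, property (c) is a constructible condition on $a$. It is therefore enough to check it at the generic point of $\cA$. Let $F$ be the function field of $\cA$, and let $Z\subset\overline{F}^{\,n}$ now denote the set of stray roots of the generic system.

Consider the tuples $(a,z_1,\ldots,z_{t^n})$ in which the $z_i\in U$ are distinct simple roots of $g$ forming an $e_0$-independent set. They form a variety which is \'etale over $\cA$ by the Jacobian criterion, and which is nonempty because of $a^0$. It therefore dominates $\cA$. So $Z$ has an $e_0$-independent subset $B$ with $t^n$ elements.

The generic fibre of $\Gamma_2\to\cA$ is irreducible, so $\Aut(\overline{F}/F)$ acts $2$-transitively on $Z$. This action preserves $e_0$-independence of subsets. Fix $z\in Z$. After moving $B$ we may assume $z\in B$. For $w\in W:=Z\setminus\{z\}$, let $\ell_w$ be evaluation at $x_w$ on polynomials of degree at most $e_0$, taken modulo evaluation at $x_z$. A subset $A\subseteq W$ indexes an independent subfamily exactly when $A\cup\{z\}$ is $e_0$-independent. The stabilizer of $z$ is transitive on $W$, and $B\setminus\{z\}$ indexes an independent subfamily. Since $t^n\geq27$,
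\[ |W|\leq\bigl(1+\tfrac1n\bigr)^nt^n-1<2.72\,t^n-1\leq3(t^n-1). \]
By Lemma \ref{lem:three}, $W=A_1\cup A_2\cup A_3$ with each $A_i\cup\{z\}$ being $e_0$-independent. The product of separators for $z$ in these three sets is a separator for $z$ in $Z$ of degree at most $3e_0$.

\smallskip\noindent
{\it Proof of (d).} The blow-up of $\Kb^n$ along $I$ is an irreducible $n$-dimensional subvariety of $\Kb^n\times\mathbb{P}^{s-1}$. So its part $Y$ over $X$ has dimension at most $n-1$. For each $(P,[T])\in Y$, the equation $a(P)T=0$ imposes $n$ independent linear conditions on $a$. For general $a$ it thus has no solution on $Y$. The fibre of $Y$ over $P$ is $\operatorname{Proj}\bigoplus_kI_P^k/\fm_PI_P^k$, and the entries of $a(P)T$ are the images of the $g_i$ in degree one. As they have no common zero on this fibre, $I_P^{k+1}=(g)_PI_P^k+\fm_PI_P^{k+1}$ for large $k$. Nakayama's lemma shows that $(g)_P$ is a reduction of $I_P$.

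Finally, suppose $I_P/\fm_PI_P$ has dimension $m\leq n$. The linear map sending $a$ to the class of $g$ in $(I_P/\fm_PI_P)^n$ is onto. So the $a$ for which the $g_i$ fail to generate $I_P$ form a set of codimension $n-m+1$. Under Forster's condition such points $P$ vary in dimension at most $n-m$, and a general $a$ fails at none of them.
\end{proof}

\section{Linkage, Residues, and the Proof of the Main Theorem}
\label{sec:proof}

\subsection{Erasing Roots Along Lines}
The determinant used in Step 3 below is the classical one from the theory of linkage; see \cite{Wi}. All we need about it is Cramer's rule.

\begin{prop}
\label{prop:erase}
Let $n\geq3$, and let $g_1,\ldots,g_n\in S$ have degree at most $D$. Let $Z$ be a finite $e$-independent set of simple roots of $g$, stable under $\Aut(\Kb/K)$. Suppose that each $z\in Z$ is the only root of $g$ on $L_z$. Then there are $G_1,\ldots,G_n\in S$, of degree at most $(n-1)(3e+5D)$, such that $G$ has no root in $Z$ and $(G)_P=(g)_P$ for every $P\notin Z$.
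\end{prop}

\begin{proof}
We first settle the field of definition. Simple roots have coordinates separable over $K$. The conditions on a separator for $z$ are linear and stable under the Galois group of $K(z)$, so there is a separator $\sigma_z\in K(z)[x]$ of degree at most $e$. All other objects attached to $z$ below are obtained from $\sigma_z$ and $g$ by polynomial arithmetic over $K(z)$. We make our choices for one point in each Galois orbit and transport them to its conjugates. Every sum over $Z$ then has coefficients in $K$.

Restricting $g$ to $L_z$ gives
\[ g(x_z,y)=(y-y_z)\,v_z(y), \]
where $v_z=(v_{z,1},\ldots,v_{z,n})$ has degree at most $D-1$. The vector $v_z(y)$ is nonzero for $y\neq y_z$ by hypothesis, and for $y=y_z$ because $z$ is simple. Multiply $g$ by a general matrix in $\mathrm{GL}_n(K)$. Then each $v_{z,2}$ is a nonzero polynomial, and $v_{z,3}$ vanishes at none of its finitely many roots. So $v_{z,2}$ and $v_{z,3}$ are coprime for all $z\in Z$.

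\smallskip\noindent
{\it Step 1: the first equation becomes linear on each line.} Choose polynomials $r_z(y)$ and $s_z(y)$ of degree at most $D-1$ with $v_{z,1}+r_zv_{z,2}+s_zv_{z,3}=1$. Put
\[ H_1:=g_1+\sum_{z\in Z}\sigma_z(x)\bigl(r_z(y)g_2+s_z(y)g_3\bigr). \]
Then $H_1$ restricts to $y-y_z$ on $L_z$. Its total degree is at most $e+2D-1$, and its degree in $y$ is at most $2D-1$.

\smallskip\noindent
{\it Step 2: the other equations vanish on each line, with constant normal derivatives.} Fix $z$. Let $\xi:=x-x_z$, and let $\fl_z:=(\xi_1,\ldots,\xi_{n-1})$ be the ideal of $L_z$. For $i\geq2$ we have, modulo $\fl_z^2$,
\[ H_1\equiv(y-y_z)+\xi\cdot\alpha(y),\qquad g_i\equiv(y-y_z)v_{z,i}(y)+\xi\cdot\beta_i(y). \]
Here $\alpha$ and $\beta_i$ are vectors of $n-1$ polynomials, of degrees at most $2D-1$ and $D-1$. Divide by $y-y_z$ with remainder:
\[ \beta_i(y)-v_{z,i}(y)\alpha(y)=\kappa_{z,i}+(y-y_z)\theta_i(y), \]
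where $\kappa_{z,i}$ is a constant vector. The polynomial $c_{z,i}:=v_{z,i}(y)+\xi\cdot\theta_i(y)$ has degree at most $3D-2$, and expanding the product gives
\[ g_i-c_{z,i}H_1\equiv\xi\cdot\kappa_{z,i}\pmod{\fl_z^2}. \]

To glue these choices, write $\sigma_z\equiv1+\lambda_z\pmod{\fl_z^2}$ with $\lambda_z$ a linear form in $\xi$, and put $\chi_z:=\sigma_z^2(1-2\lambda_z)$. Then $\chi_z\equiv1\pmod{\fl_z^2}$, and $\chi_z\in\fl_w^2$ for $w\neq z$. Define
\[ H_i:=g_i-\Bigl(\sum_{z\in Z}\chi_zc_{z,i}\Bigr)H_1\qquad(2\leq i\leq n). \]
These polynomials have degree at most $(2e+1)+(3D-2)+(e+2D-1)=3e+5D-2$, and for every $z\in Z$,
\begin{equation}
\label{eq:normal}
H_i\equiv(x-x_z)\cdot\kappa_{z,i}\pmod{\fl_z^2}.
\end{equation}
We obtained $H$ from $g$ by elementary row operations. So $(H)=(g)$, and each $z\in Z$ is a simple root of $H$. By \eqref{eq:normal}, the last $n-1$ rows of the Jacobian matrix of $H$ at $z$ are $(\kappa_{z,i},0)$. Hence $\kappa_z:=\det(\kappa_{z,2},\ldots,\kappa_{z,n})$ is nonzero.

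\smallskip\noindent
{\it Step 3: the first equation becomes $1$ on each line.} Since $H_2,\ldots,H_n\in\fl_z$, we can write
\[ (H_2,\ldots,H_n)^T=M_z\,(x-x_z)^T, \]
where $M_z$ is a square matrix with entries of degree at most $3e+5D-3$. Put $\Delta_z:=\det(M_z)/\kappa_z$. On $L_z$ the matrix $M_z$ equals the Jacobian matrix of $H_2,\ldots,H_n$ with respect to $x$. So $\Delta_z=1$ on $L_z$, by \eqref{eq:normal}. Cramer's rule gives $\fl_z\Delta_z\subseteq(H_2,\ldots,H_n)$, and therefore
\begin{equation}
\label{eq:cramer}
\Delta_z\in(H_2,\ldots,H_n)_P\qquad\text{for every }P\notin L_z.
\end{equation}
Define $G_i:=H_i$ for $i\geq2$, and
\[ G_1:=H_1+\sum_{z\in Z}(1-y+y_z)\,\Delta_z. \]
All the $G_i$ have degree at most $(n-1)(3e+5D)$.

If $P$ lies on none of the lines $L_z$, then \eqref{eq:cramer} gives $(G)_P=(H)_P=(g)_P$. Suppose instead that $P\in L_z$. The lines are disjoint and $H_2,\ldots,H_n$ vanish at $P$, so \eqref{eq:cramer} gives $\Delta_w(P)=0$ for $w\neq z$. Hence $G_1(P)=1$ and $(G)_P$ is the unit ideal. For $P\neq z$, the ideal $(g)_P$ is also the unit ideal, by hypothesis.
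\end{proof}

\subsection{A Residue Count}
Mumford \cite{Mu} showed that the trace of a regular $2$-form vanishes along a family of rationally equivalent zero-cycles. The form $dx_1\wedge dx_2$ has a pole at infinity, so its trace need not vanish, but we can bound the rank of the trace. The identity we use is a case of the reciprocity law for absolute differential forms (compare \cite{BE}). We derive it from the ordinary residue theorem.

\begin{thm}
\label{thm:lower}
Let $n\geq2$, and let $p_1,\ldots,p_N\in\C^n$ be points whose $nN$ coordinates are algebraically independent over $\Q$. If $G_1,\ldots,G_n\in\C[x_1,\ldots,x_n]$ have zero set $\{p_1,\ldots,p_N\}$, then
\[ \deg G_1\cdots\deg G_{n-1}\geq\tfrac29N. \]
\end{thm}

\begin{proof}
Consider the irreducible components of $V(G_1,\ldots,G_{n-1})$ which contain some $p_i$. Each has dimension at least one and meets $V(G_n)$ in a nonempty finite set. So each is a curve on which $G_n$ is not identically zero. By B\'ezout's inequality \cite[Theorem 1]{He}, the degrees of these curves add up to at most $\deg G_1\cdots\deg G_{n-1}$.

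Extend the coordinates $p_{ij}$ to a transcendence basis of $\C$ over $\Q$. The partial derivatives with respect to this basis extend to derivations of $\C$. Let $\cD$ be the $2N$-dimensional complex vector space spanned by the derivations $\partial/\partial p_{i1}$ and $\partial/\partial p_{i2}$.

Let $C$ be one of our curves and let $G$ be the restriction of $G_n$ to $C$. Given $\partial,\partial'\in\cD$, extend them to derivations of the function field $\C(C)$, and form the rational differential
\[ \eta:=\det\begin{pmatrix} dG/G&\partial G/G&\partial'G/G\\ dx_1&\partial x_1&\partial'x_1\\ dx_2&\partial x_2&\partial'x_2\end{pmatrix}\in\Omega_{\C(C)/\C}. \]
Let $P$ be a point of the smooth projective model of $C$, with local parameter $\tau$, so that $\C(C)\subset\C((\tau))$. We can also let $\partial$ act on $\C((\tau))$ coefficient by coefficient. The difference between the two actions is a $\C$-linear derivation $\C(C)\to\C((\tau))$, and hence is a multiple of $d/d\tau$. Switching from one action to the other thus adds a multiple of the first column to the second, and leaves $\eta$ unchanged. The same holds for $\partial'$.

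We therefore compute at $P$ with the coefficientwise action. This shows that $B_P(\partial,\partial'):=\Res_P\eta$ is an alternating bilinear form on $\cD$. The residue theorem gives
\begin{equation}
\label{eq:recip}
\sum_PB_P=0.
\end{equation}
Write $G=\tau^mU$, where $U$ is a unit in $\C[[\tau]]$. Then $\partial G/G=\partial U/U$ has no pole, and $dG/G$ has at most a simple pole, with residue $m$.

Suppose that $P$ lies over a point $Q\in\C^n$. Then $dG/G$ is the only entry that can have a pole, and
\[ B_P(\partial,\partial')=m\,(\partial Q_1\,\partial'Q_2-\partial'Q_1\,\partial Q_2). \]
Here $m\geq0$, and $m>0$ exactly when $Q$ is one of the $p_i$. Summing over all such $P$ on all our curves gives the form $\sum_im_i\,dp_{i1}\wedge dp_{i2}$, with positive integers $m_i$. This form has rank $2N$ on $\cD$.

Suppose now that $P$ lies at infinity, and let $\mu=\mu_P:=\max_j(-\ord_Px_j)\geq1$. Expand $\eta/d\tau$ along its second column. The cofactor of $\partial G/G$ has order at least $-2\mu-1$. The cofactors of $\partial x_1$ and $\partial x_2$ have order at least $-\mu-1$. Assume that $\partial$ kills the coefficients of $\tau^0,\ldots,\tau^{2\mu}$ in $U$, and the coefficients of $\tau^{-\mu},\ldots,\tau^{\mu}$ in $x_1$ and $x_2$. Then $\partial U/U$ has order at least $2\mu+1$, and $\partial x_1,\partial x_2$ have order at least $\mu+1$. So $\eta$ is regular at $P$ for every $\partial'$. We have imposed $3(2\mu+1)$ linear conditions on $\partial$, and therefore
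\[ \operatorname{rank}B_P\leq6\mu_P+3\leq9\mu_P. \]

The $\mu_P$ are the intersection multiplicities with the hyperplane at infinity, so on each curve $C$ they add up to $\deg C$. Sum \eqref{eq:recip} over all our curves and compare ranks. This gives $2N\leq9\sum_C\deg C\leq9\deg G_1\cdots\deg G_{n-1}$.
\end{proof}

\subsection{The Proof of the Main Theorem}
We begin with (1)--(3). Let $h$ be the greatest common divisor of the given generators of $I$, so that $I=hI'$ and $\deg h\leq d$. The ideal $I'$ is generated in degree at most $d$. It is isomorphic to $I$ as a module and $V(I')\subseteq V(I)$, so it inherits Forster's condition from $I$. If $G$ has one of the properties (1)--(3) for $I'$, then $hG$ has that property for $I$. We may thus assume that the generators have no common factor, provided we add $d$ to the final degree bound.

For $n=2$, Section \ref{sub:plane} now gives (1) with degree at most $3d^2+d$.

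Let $n\geq3$, and take $g$ and $Z$ from Proposition \ref{prop:general}. By (b) and (c), each $z\in Z$ is the only root of $g$ on $L_z$. So Proposition \ref{prop:erase} applies with $D=(n+1)d$ and $e=3e_0$. The resulting $G$ has no root outside $V(I)$, and $(G)_P=(g)_P\subseteq I_P$ for all $P\in V(I)$. This proves (1).

It also shows that $(G)_P\subseteq I_P$ at every point $P$. By (d), $(G)_P$ is everywhere a reduction of $I_P$, and equals $I_P$ under Forster's condition. Inclusions and equalities of ideals can be checked locally and after extending scalars to $\Kb$. So $(G)\subseteq I$, and (3) holds. For (2), the supports of the modules $I^{k+1}/(G)I^k$ form a decreasing chain of closed sets with empty intersection. One of them is therefore empty.

It remains to bound the degree. Since $n^{1/(n-1)}\leq\sqrt3$ for $n\geq3$, we have $q\leq(\sqrt3+1)d^{1/(n-1)}$. Also $e\leq3(n-1)ndq$ and $9(\sqrt3+1)<25$. Including the factor $h$, the degree is at most
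\begin{align*}
(n-1)(3e+5D)+d&\leq9n(n-1)^2dq+(5n^2-4)d\\
&\leq\bigl(25n(n-1)^2+5n^2-4\bigr)d^{\,n/(n-1)}\\
&\leq25n^3d^{\,n/(n-1)}.
\end{align*}

We turn to (4). Let $N:=\binom{n+d-1}{n}\geq d^n/n!$ be the number of monomials of degree less than $d$. Let $b$ be the largest integer less than $d^{\,n/(n-1)}/(5n)$. Since $n!\leq n^{n-1}$,
\[ b^{n-1}<\frac{d^n}{(5n)^{n-1}}\leq\frac{d^n}{5\,n!}<\tfrac29N. \]
Consider the statement that $\{p_1,\ldots,p_N\}$ is the zero set of $n$ polynomials of degree at most $b$. By quantifier elimination it is equivalent, over all algebraically closed fields of characteristic zero, to one Boolean combination of polynomial equations over $\Q$ in the $p_{ij}$. By Theorem \ref{thm:lower}, it is false at an algebraically independent tuple. So it is false at every tuple where a certain nonzero polynomial $\Phi\in\Q[p_{ij}]$ does not vanish.

Let $\Psi$ be the determinant of the $N\times N$ matrix obtained by evaluating the monomials of degree less than $d$ at $p_1,\ldots,p_N$. It is a nonzero polynomial, because these monomials are linearly independent functions. Choose integer points with $\Phi\Psi\neq0$, and let $X:=\{p_1,\ldots,p_N\}$. Any $n$ polynomials with zero set $X$ include one of degree greater than $b$.

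Finally, since $\Psi\neq0$, each monomial of degree $d$ agrees on $X$ with a polynomial of degree less than $d$. The differences generate an ideal of colength at most $N$ which vanishes at the $N$ distinct points of $X$. So they generate the ideal of $X$, and (4) is proved. \qed

\end{document}
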